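\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem*{conv}{Convention}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{thm}
\def\Hom{\mathsf{Hom}}
\def\lhom{\mathsf{\underline{Hom}}}
\def\End{\mathsf{End}}
\def\lend{\mathsf{\underline{End}}}
\def\Ext{\mathsf{Ext}}
\def\Tor{\mathsf{Tor}}
\def\cm{\mathsf{CM}}
\def\lcm{\mathsf{\underline{CM}}}
\def\ds{\mathsf{D_{sg}}}
\def\tw{\mathsf{Tw}}
\def\tr{\mathsf{tr}}
\def\sym{\mathsf{Sym}}
\def\m{\mathfrak{m}}
\def\cc{\mathfrak{c}}
\def\ev{\mathrm{ev}}
\def\od{\mathrm{odd}}
\def\hf{\tfrac12}
\begin{document}
\title[Singular equivalences and Kn\"orrer periodicity]{Singular equivalences and Kn\"orrer periodicity\\ for isolated hypersurface singularities}
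\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $R$ and $S$ be isolated hypersurface singularities over $\mathbb{C}$ whose singularity categories are equivalent as triangulated categories.
No enhancement and no grading is assumed to be preserved.
We prove that $R$ and $S$ differ only by Kn\"orrer periodicity if both are weighted homogeneous, or if one of them has corank at most two.
In particular, weighted homogeneous singularities of a given dimension, as well as all plane curve singularities, are classified by their singularity categories.
For arbitrary $R$ and $S$ we show that the corank, the parity of the dimension and the weighted tangent cones of the residual parts agree.
In multiplicity at least three, every triangle equivalence is shown to fix the residue field up to shift.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

It is an old problem of representation theory to decide how much of a ring survives in its stable category.
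For a commutative noetherian ring $R$, the relevant category is the {\em singularity category}
$$
\ds(R)=\mathsf{D^b}(\operatorname{\mathsf{mod}}R)/\mathsf{K^b}(\operatorname{\mathsf{proj}}R)
$$
of Buchweitz \cite{B}.
Two rings are {\em singularly equivalent} when their singularity categories are triangle equivalent.
Matsui and Takahashi \cite[Question 1.1]{MT} ask when singular equivalences exist, in the wider setting of additive categories.
They construct many of them between stable categories of resolving subcategories, and contrast this with the observed scarcity of triangle equivalences over commutative rings.
Our aim is to turn this scarcity into a theorem for hypersurfaces.

We work over $k=\mathbb{C}$.
An {\em isolated hypersurface singularity} is a ring $R=k[[x_1,\dots,x_n]]/(f)$, where $n\ge1$ and $f\in(x_1,\dots,x_n)^2$ has an isolated critical point.
By the splitting lemma \cite{AGV}, in suitable coordinates one has
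$$
f=f'(x_1,\dots,x_c)+x_{c+1}^2+\cdots+x_n^2,\qquad f'\in(x_1,\dots,x_c)^3.
$$
The number $c$ is the {\em corank} of $R$, and $f'$ is its {\em residual part}.
Let us call two such rings {\em Kn\"orrer equivalent} if, up to isomorphism, one arises from the other by adding an even number of squares of new variables to the equation.
Kn\"orrer equivalent rings are singularly equivalent \cite{Kn}.
For hypersurfaces, the question of Matsui and Takahashi therefore takes the following form.

\begin{ques}\label{q}
Must singularly equivalent isolated hypersurface singularities be Kn\"orrer equivalent?
\end{ques}

The answer is known when the triangulated category is replaced by its canonical dg enhancement; see \cite[Theorem 5.9]{HK} and \cite[Theorem 1.4]{Ka}, and also \cite{D,Ef} for $2$-periodic enhancements.

\begin{thm}[Hua--Keller, Kalck]\label{hk}
Two isolated hypersurface singularities with quasi-equivalent dg singularity categories are Kn\"orrer equivalent.
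\end{thm}

This theorem rests on Hochschild cohomology, as do the Torelli theorems for graded matrix factorizations in \cite{HR,LRZ}.
That tool is unavailable for Question \ref{q}, since a triangulated category over a field may have several enhancements; see \cite{RSV} for instance.
As far as we know, the question has been settled only in special situations where the enhancement is unique.
These are the simple singularities, which can also be told apart by their Auslander--Reiten quivers (see \cite{Y}, and \cite{T} for positive characteristic), and the compound Du Val singularities having a small resolution \cite{JKM}.
The singular locus is an invariant for hypersurfaces \cite{Ma}, but here it is a single point.

Our first theorem answers Question \ref{q} for two large classes.

\begin{thm}\label{thma}
Let $R$ and $S$ be isolated hypersurface singularities.
Assume that either
\begin{enumerate}[\rm(a)]
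\item
$R$ and $S$ are weighted homogeneous, or
\item
$R$ has corank at most two.
\end{enumerate}
Then $R$ and $S$ are singularly equivalent if and only if they are Kn\"orrer equivalent.
In particular, when $\dim R=\dim S$, one has $\ds(R)\cong\ds(S)$ if and only if $R\cong S$.
\end{thm}

In case (a) the categories are the ungraded ones, and the weights are not assumed to agree.
For example, a smooth projective hypersurface of degree at least three is determined by the singularity category of the vertex of its cone.
Case (b) covers every reduced plane curve singularity $f(x,y)=0$ and every isolated threefold singularity $uv=f(x,y)$.
In that case $S$ may be any complete noetherian local $k$-algebra, because being an isolated hypersurface singularity is a singular invariant \cite[\S2]{Ka}.

Theorem \ref{thma} is based on the next result, which needs no additional hypothesis.

\begin{thm}\label{thmb}
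Let $R$ and $S$ be singularly equivalent isolated hypersurface singularities, with residual parts $f$ and $g$.
\begin{enumerate}[\rm(1)]
\item
$R$ and $S$ have the same corank $c$, and $\dim R\equiv\dim S\pmod2$.
\item
If $R$ and $S$ have multiplicity at least three, then every triangle equivalence $\ds(R)\to\ds(S)$ takes $k$ to $k$ or $k[1]$.
\item
Give $x_1,\dots,x_c$ weights in the open interval $(0,\hf)$ such that all monomials of $f$ have weight at least $1$.
Then there are an automorphism $\varphi$ of $k[[x_1,\dots,x_c]]$ and a scalar $\lambda\ne0$ such that all monomials of $\varphi(g)-\lambda f$ have weight greater than $1$.
\end{enumerate}
In particular, if $\dim R=\dim S$, then $R$ and $S$ have isomorphic tangent cones and equal multiplicities.
\end{thm}

The parity statement in (1) answers the triangulated form of a question of Keller and Shinder \cite[Question 1.3]{Ka}.
Assertion (3) shows that the Milnor number and the topological type of a semi-weighted homogeneous singularity are singular invariants as well (Corollary \ref{semi}).
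It says nothing about the terms of weight greater than $1$.
Accordingly, we do not claim an affirmative answer to Question \ref{q} in general, nor that a given equivalence lifts to the enhancements.

Here is the plan of the paper.
Section \ref{s2} collects the facts on hypersurfaces that we use.
In Section \ref{s3} we test natural transformations on thickened polar curves, and deduce Theorem \ref{thmb}(1)(2).
In Section \ref{s4} we recover a plane curve from its normalization and conductor, which gives Theorem \ref{thma}(b).
Section \ref{s5} describes the subcategory of $\ds(S)$ generated by $k$ in terms of polyvector fields, following Seidel \cite{Se2} and Efimov \cite{Ef}.
In Section \ref{s6} we transport graded $R$-modules to this description.
By deforming the weights continuously, we obtain Theorem \ref{thmb}(3) and then Theorem \ref{thma}(a).

\begin{conv}
All ring homomorphisms and functors are $k$-linear, and all modules are finitely generated.
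We put $Q=k[[x_1,\dots,x_n]]$ with maximal ideal $\m$, and $V=(\m/\m^2)^*$ with basis $\theta_1,\dots,\theta_n$ dual to the $x_i$.
We write $\Lambda=\Lambda^{\ev}\oplus\Lambda^{\od}$ for the exterior algebra of $V$, and $\theta_I$ for its monomials.
Morphism spaces in a singularity category are denoted by $\lhom$, and MCM stands for maximal Cohen--Macaulay.
\end{conv}

\section{Singularity categories of hypersurfaces}\label{s2}

In this section $R=Q/(f)$ is an isolated hypersurface singularity.
We list the known results to be used, and then prove two lemmas of a standard nature.

\begin{rem}\label{facts}
\begin{enumerate}[(1)]
\item
The category $\ds(R)$ is equivalent to the stable category $\lcm(R)$ of MCM modules and to the homotopy category of matrix factorizations of $f$ \cite{B,E}.
It is Hom-finite and Krull--Schmidt.
The Eisenbud operator identifies $[2]$ with the identity, so that $\lhom^*(X,Y)$ is $\mathbb{Z}/2$-graded.
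If $M$ is MCM, then every morphism in $\ds(R)$ from $M$ to a module comes from a homomorphism.
\item
The algebra $\lend^*(k)$ is the Clifford algebra of the quadratic part of $f$ on $V=\Ext_R^1(k,k)$; see \cite{D}.
If $f\in\m^3$, it is $\Lambda$, so $k$ is indecomposable and $k\ncong k[1]$.
If the quadratic part has rank one, then $k$ is indecomposable and $k\cong k[1]$.
\item
For a matrix factorization $X$ with differential $d$ and a morphism $\phi:X\to X[n]$, put
$$
\tr_X(\phi)=\operatorname{Res}\left[\frac{\operatorname{str}(\phi\,\partial_1d\cdots\partial_nd)\,dx_1\cdots dx_n}{\partial_1f,\dots,\partial_nf}\right].
$$
For $\phi:X\to Y$ and $\psi:Y\to X[n]$ one has $\tr_X(\psi\phi)=\tr_Y(\phi[n]\psi)$, and this pairing is nondegenerate \cite{DM,Mu}.
Thus $[n]$ is a Serre functor.
The differential of a cone is block triangular.
Hence, for $n$ even and $y\in Q$, the function $X\mapsto\tr_X(y\cdot1_X)$ factors through the Grothendieck group of $\ds(R)$.
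\item
If $n\ge2$, the class of $k$ in this Grothendieck group is zero.
Indeed, the normalization $k[[t]]$ of a one-dimensional quotient domain of $R$ fits into an exact sequence $0\to k[[t]]\to k[[t]]\to k\to0$.
\item
If $R$ has corank zero, then $\ds(R)$ is semisimple.
It has one indecomposable object if $\dim R$ is even and two otherwise; see \cite[\S6]{MT}.
\end{enumerate}
\end{rem}

\begin{lem}\label{killed}
Let $N$ be an indecomposable object of $\ds(R)$ with $\m\,\lend(N)=0$.
Then $N$ is a direct summand of $k\oplus k[1]$.
\end{lem}

\begin{proof}
We may assume that $N$ is the cokernel of $\phi$ for an $r\times r$ matrix factorization $(\phi,\psi)$ with entries in $\m$.
Let $K$ be the Koszul complex of $x_1,\dots,x_n$ over $R$.
The cone of $x_i$ on a direct sum of shifts of $N$ splits, so $N$ is a direct summand of $K\otimes_RN$ in $\ds(R)$.

The homology modules $H_i=\Tor_i^Q(N,k)$ of $K\otimes_RN$ are $k$-vector spaces, and they vanish for $i\ge2$.
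The surjection $R^r\to N$ induces a map $K^r\to K\otimes_RN$.
It is bijective on $H_0$, and it is zero on $H_1$, where it is given by $\psi\otimes k$.
By naturality of truncation triangles, the connecting morphism $H_0\to H_1[2]$ of $K\otimes_RN$ vanishes.
Hence $K\otimes_RN\cong H_0\oplus H_1[1]$, and the Krull--Schmidt property gives the assertion.
\end{proof}

Put $R^\sharp=Q[[z]]/(z^2-f)$.
The next proof uses the description of $\lcm(R^\sharp)$ by equivariant objects, which goes back to \cite{Kn}; see also \cite{CW}.

\begin{lem}\label{square}
If isolated hypersurface singularities $R$ and $S$ are singularly equivalent, then so are $R^\sharp$ and $S^\sharp$.
\end{lem}

\begin{proof}
As the suspension of matrix factorizations we take the involution $(\phi,\psi)[1]=(\psi,\phi)$.
An MCM $R^\sharp$-module is a free $Q$-module with an endomorphism whose square is $f$.
Equivalently, it is a pair $(X,e)$ of a matrix factorization $X$ and a morphism $e:X\to X[1]$ with $e[1]e=1$.
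The forgetful functor $G$ and the functor $H:X\mapsto X\oplus X[1]$ are exact and adjoint to each other on both sides.
The identity is a retract of $HG$, since $2$ is invertible.

It follows that $\lcm(R^\sharp)$ is equivalent to the category of such pairs $(X,e)$ formed in $\ds(R)$.
Indeed, the comparison functor is fully faithful by averaging.
It is dense because each pair is a summand of some $HX$ and $\lcm(R^\sharp)$ is idempotent complete.
In these terms the suspension is $(X,e)\mapsto(X[1],-e[1])$.
A triangle is exact if and only if its image under $G$ is exact, since it is a summand of its image under $HG$.

Let $F:\ds(R)\to\ds(S)$ be a triangle equivalence with structure isomorphism $\xi_X:F(X[1])\to(FX)[1]$.
Then $u_X=\xi_X[1]\,\xi_{X[1]}$ is a natural automorphism of $F$, and $u_X[1]\xi_X=\xi_Xu_{X[1]}$.
Choose a square root of each nonzero scalar.
Functional calculus in the finite-dimensional algebras $\lend(FX)$ then yields a natural automorphism $r=u^{-1/2}$ which commutes with $\xi$ in the same way.
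The isomorphisms $\varepsilon_X=\xi_Xr_{X[1]}$ satisfy $\varepsilon_X[1]\varepsilon_{X[1]}=1$.
Therefore $(X,e)\mapsto(FX,\varepsilon_XF(e))$ is an equivalence between the categories of pairs.
It commutes with the suspensions by means of $\xi$, and it preserves exact triangles because $F$ does.
\end{proof}

\section{Singular equivalences and the residue field}\label{s3}

The goal of this section is Theorem \ref{thmb}(1)(2).
Through an equivalence $\ds(R)\cong\ds(S)$, the elements of $S$ act on $\ds(R)$ as natural transformations.
We begin by examining how such transformations act on $k$.

\begin{prop}\label{center}
Let $R=Q/(f)$ be an isolated hypersurface singularity with $f\in\m^3$.
Let $z$ be a natural endomorphism of the identity functor of $\ds(R)$.
Then $z_k\in\Lambda^{\ev}$ belongs to $\Lambda^0+\Lambda^n$.
\end{prop}

\begin{proof}
It is enough to show that
\begin{equation}\label{vanish}
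\tr_k(\theta_Iz_k)=0\quad\text{whenever }1\le|I|\le n-2\text{ and }|I|\equiv n\pmod2.
\end{equation}
Indeed, the case $z=1$ shows that $\tr_k$ kills these $\theta_I$, while $\tr_k(\Lambda^n)\ne0$ by nondegeneracy.
So \eqref{vanish} says that the monomial complementary to $\theta_I$ does not occur in $z_k$.

We may assume $I=\{1,\dots,q\}$.
The $q+1$ series $\partial_1f,\dots,\partial_qf$ and $\det(\partial_i\partial_jf)_{i,j\le q}$ lie in $\m$, and $q+1<n$.
Hence they are killed by a module-finite homomorphism $\gamma:Q\to k[[t]]$.
Choose $(b_{ij})\in\mathrm{GL}_q(k[[t]])$ whose first column lies in the kernel of the matrix $(\gamma(\partial_i\partial_jf))_{i,j\le q}$.
Set
$$
C=k[[t]]/(\gamma(f)),\qquad
\Pi=C[u_1,\dots,u_q]/(u_1^3,\ u_1^2u_i,\ u_iu_j\mid i,j\ge2),\qquad
\Pi_0=C[u_1]/(u_1^2).
$$
We regard $\Pi_0$ and $C$ as quotient rings of $\Pi$.
Define $Q\to\Pi$ by $x_i\mapsto\gamma(x_i)+\sum_jb_{ij}u_j$ for $i\le q$, and by $x_i\mapsto\gamma(x_i)$ for $i>q$.
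The Taylor expansion of the image of $f$ has no constant term, no linear term and no quadratic term involving $u_1$.
All remaining monomials vanish in $\Pi$.
Thus $\Pi$ is a module-finite $R$-algebra.

Let $\epsilon^2=0$.
For a $\Pi_0$-module $L$ and $j\ge2$, let $\xi_j\in\Ext_R^1(L,L)$ be the class of the $\Pi$-module $L[\epsilon]$ on which $u_j$ acts as $\epsilon$.
These classes commute with $\Pi_0$-homomorphisms.
For $\zeta\in\Ext_R^1(L,L)$ put $\tau(\zeta)=\tr_L(\xi_q\cdots\xi_2\,\zeta\,z_L)$.
Remark \ref{facts}(3) and the naturality of $z$ give
\begin{equation}\label{cyc}
\tau(\zeta h)=\tau(h\zeta)\quad\text{for }h\in\Hom_{\Pi_0}(L,L')\text{ and }\zeta\in\Ext_R^1(L',L).
\end{equation}
For a $C$-module $M$, let $\eta_M\in\Ext_R^1(M,M)$ be the class of $M\otimes_C\Pi_0$.

\begin{claim*}
The function $M\mapsto\tau(\eta_M)$ is additive on short exact sequences of $C$-modules.
\end{claim*}

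\begin{proof}[Proof of Claim]
Let $0\to M_1\to M_2\xrightarrow{p}M_3\to0$ be exact.
Make $G=M_2\oplus M_3$ a $\Pi_0$-module by $u_1(m,m')=(0,pm)$.
There are obvious $\Pi_0$-homomorphisms $i_1:M_1\to G$, $i_3:M_3\to G$ and $r:G\to M_2$.
For $a,b\in k$, let $\zeta_{a,b}\in\Ext_R^1(G,G)$ be the class of $G[\epsilon]$ with the action
$$
u_1(m,m')=(a\epsilon m,\ pm+b\epsilon m'),\qquad u_2=\cdots=u_q=0.
$$
This is a $\Pi$-module, as $u_1^3$ acts as zero.
Its class is linear in $(a,b)$.

The extension $\zeta_{0,1}$ is the pushout along $i_3$ of its submodule $G\oplus\epsilon M_3$, viewed as an extension of $G$ by $M_3$.
The pullback of the latter along $i_3$ is $\eta_{M_3}$.
So $\tau(\zeta_{0,1})=\tau(\eta_{M_3})$ by \eqref{cyc}.

Similarly, $\zeta_{1,0}$ is the pullback along $r$ of the extension $M_2\oplus\epsilon G$ with $u_1m=\epsilon(m,0)$.
The pushout of the latter along $r$ is $\eta_{M_2}$.
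So $\tau(\zeta_{1,0})=\tau(\eta_{M_2})$.

Finally, consider the extension
$$
\zeta:\ 0\to M_1\xrightarrow{u_1}M_2\otimes_C\Pi_0\to G\to0,
$$
which satisfies $\zeta i_1=\eta_{M_1}$.
For $(a,b)=(1,-1)$ the element $u_1^2$ kills $G[\epsilon]$.
Hence $m\mapsto(m,0)$ extends to a $\Pi$-homomorphism $M_2\otimes_C\Pi_0\to G[\epsilon]$, which sends $u_1m$ to $(\epsilon m,pm)$.
This shows $i_1\zeta=\zeta_{1,-1}$.
Therefore $\tau(\eta_{M_1})=\tau(\zeta_{1,-1})=\tau(\eta_{M_2})-\tau(\eta_{M_3})$.
\end{proof}

If $\gamma(f)=0$, the sequence $0\to C\xrightarrow{t}C\to k\to0$ gives $\tau(\eta_k)=0$.
Suppose $\gamma(f)\ne0$.
A finite $Q$-free resolution of $k[[t]]$ then reduces modulo $f$ to an $R$-free resolution of $C$.
So $C$ is zero in $\ds(R)$, and $0=\tau(\eta_C)=(\dim_kC)\,\tau(\eta_k)$.
Thus $\tau(\eta_k)=0$ in both cases.

On the module $k$, the classes $\eta_k,\xi_2,\dots,\xi_q$ are the vectors $\sum_ib_{ij}(0)\theta_i$ for $j=1,\dots,q$.
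Their product is a nonzero multiple of $\theta_I$, and \eqref{vanish} follows.
\end{proof}

The following is the main result of this section.
The use of Serre functors to detect parity is taken from \cite{Ka}.

\begin{thm}\label{res}
Let $R=Q/(f)$ and $S=k[[y_1,\dots,y_m]]/(g)$ be isolated hypersurface singularities.
Assume that $f\in\m^3$ and that the quadratic part of $g$ has rank at most one.
Let $F:\ds(R)\to\ds(S)$ be a triangle equivalence.
Then $Fk$ is isomorphic to $k$ or $k[1]$, the quadratic part of $g$ is zero, and $m=n$.
\end{thm}

\begin{proof}
Serre functors are unique, so $k[n]\cong k[m]$ in $\ds(R)$.
Hence $m\equiv n\pmod 2$ by Remark \ref{facts}(2).

Fix $j$, and define a natural endomorphism $z$ of the identity of $\ds(R)$ by $F(z_X)=y_j\cdot1_{FX}$.
As $z_k$ is nilpotent, Proposition \ref{center} shows $z_k\in\Lambda^n\cap\Lambda^{\ev}$.
If $n$ is odd, this means $z_k=0$.
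If $n$ is even, then $\tr_{Fk}(Fz_k)=0$ by Remark \ref{facts}(3)(4).
The functional $\tr_{Fk}\circ F$ is nondegenerate on $\Lambda^{\ev}$, so it does not vanish on the one-dimensional ideal $\Lambda^n$.
Again $z_k=0$.

Thus every $y_j$ kills $\lend(Fk)$.
By Lemma \ref{killed} and Remark \ref{facts}(2), the object $Fk$ is isomorphic to $k$ or $k[1]$.
In particular $k\ncong k[1]$ in $\ds(S)$, so the quadratic part of $g$ is zero.
Comparing the dimensions of the two algebras $\lend^*(k)$, we get $2^n=2^m$.
\end{proof}

Theorem \ref{res} contains Theorem \ref{thmb}(2), and the corollary below contains Theorem \ref{thmb}(1).

\begin{cor}\label{red}
Let $R$ and $S$ be singularly equivalent isolated hypersurface singularities with residual parts $f$ and $g$.
Then they have the same corank $n$, and $\dim R\equiv\dim S\pmod2$.
If $n>0$, there is a triangle equivalence $\ds(Q/(f))\to\ds(Q/(g))$ taking $k$ to $k$.
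\end{cor}

\begin{proof}
If both coranks are zero, use Remark \ref{facts}(5).
Otherwise we may assume that $R$ has corank $n>0$.
By Lemma \ref{square} we may add one square to both equations, and by Kn\"orrer periodicity we may remove two squares from either.
So we may assume $R=Q/(f)$.
The morphism $\theta_1:k\to k[1]$ shows that $\ds(R)$ is not semisimple, whence $S$ has positive corank too.
After removing pairs of squares from the equation of $S$, we can apply Theorem \ref{res}.
It remains to compose the equivalence with $[1]$ if necessary.
\end{proof}

\section{Plane curve singularities}\label{s4}

In this section we settle the case of corank at most two.

\begin{thm}\label{curve}
Let $R$ and $S$ be one-dimensional isolated hypersurface singularities.
If there is a triangle equivalence $F:\ds(R)\to\ds(S)$ with $Fk\cong k$, then $R\cong S$.
\end{thm}

\begin{proof}
Let $\widetilde R=\prod_iR_i$ and $\widetilde S=\prod_jS_j$ be the normalizations, where each factor is a power series ring in one variable.
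The $R_i$ are pairwise nonisomorphic nonfree indecomposable MCM $R$-modules, and likewise for the $S_j$.

We first show $F\widetilde R\cong\widetilde S$.
Represent $FR_i$ by a nonfree indecomposable MCM module $M$.
The sequence $0\to R_i\to R_i\to k\to0$ yields an exact triangle $M\to M\xrightarrow{p}k\rightsquigarrow$, in which $p$ comes from a homomorphism.
If $p$ were zero, the first morphism would be a split epimorphism, hence invertible, and $k$ would vanish in $\ds(S)$.
So $p$ is surjective.
Its kernel is MCM, is stably isomorphic to $M$, and has the same multiplicity as $M$.
Thus the kernel is isomorphic to $M$, and we obtain an injective endomorphism $T$ of $M$ with cokernel $k$.

The algebra $\End_S(M)$ is local and module-finite over $S$, so $M$ is $T$-adically complete.
Hence $M$ is free of rank one over $k[[T]]$, and $S$ acts through a module-finite homomorphism $S\to k[[T]]$.
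This homomorphism factors through some $S_j$.
Being free over $S_j$ and indecomposable, $M$ is isomorphic to $S_j$.
The same argument applies to a quasi-inverse of $F$, and we get $F\widetilde R\cong\widetilde S$.

Let $\cc$ and $\cc'$ be the conductors of $R$ and $S$.
Since $\End_R(\widetilde R)=\widetilde R$ and $\Hom_R(\widetilde R,R)=\cc$, the functor $F$ induces an isomorphism
$$
\Gamma:=\widetilde R/\cc=\lend(\widetilde R)\cong\lend(\widetilde S)=\widetilde S/\cc'.
$$
We regard $A=R/\cc$ and $B=S/\cc'$ as subrings of $\Gamma$.
As $R$ and $S$ are Gorenstein, both have dimension $\hf\dim_k\Gamma$.
For an endomorphism $\phi$ in $\ds(R)$ put $\tau(\phi)=\tr(F\phi)$.
Then $(\phi,\psi)\mapsto\tau(\phi\psi)$ is a nondegenerate form on $\Gamma$.

We claim that $\tau$ vanishes on the subring $AB$.
The object $\widetilde R$ is isomorphic in $\ds(R)$ to the module $L=\widetilde R/R$ of finite length.
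Take $y\in S$, and let $z$ be the corresponding natural endomorphism of the identity of $\ds(R)$.
One has $\tau(z_L)=0$ by Remark \ref{facts}(3)(4).
For $a\in\m$, multiplication by $a$ factors as $L\to aL\to L$.
The cyclic property of the trace gives
$$
\tau(az_L)=\tau(az_{aL})=\tau(az_{a^2L})=\cdots=0,
$$
and the claim is proved.

Thus $AB$ is an isotropic subspace of $\Gamma$, and $\dim_kAB\le\hf\dim_k\Gamma$.
This forces $A=AB=B$.
The isomorphism $\widetilde R/\cc\cong\widetilde S/\cc'$ of products of truncated polynomial rings lifts to an isomorphism $\widetilde R\cong\widetilde S$.
The lift takes $R$, the preimage of $A$, onto $S$, the preimage of $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thma}{\rm(b)}]
By Corollary \ref{red}, it suffices to show $Q/(f)\cong Q/(g)$ for the residual parts $f,g$ when the corank $n$ is $1$ or $2$.
For $n=2$ this is Theorem \ref{curve}.
For $n=1$, note that $\ds(k[x]/(x^e))$ has exactly $e-1$ indecomposable objects.
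\end{proof}

\section{Polyvector fields and twisted complexes}\label{s5}

This section sets up a description of the subcategory generated by the residue field.
Its merit is that it permits changes of coordinates along all odd polyvector fields.

For $A_\infty$-algebras and twisted complexes we refer to \cite[Chapter I]{Se1}.
Our $A_\infty$-structures are $\mathbb{Z}/2$-graded, and signs are those of the bar construction.
A {\em cochain} is a sequence $c$ of linear maps $c_m:\Lambda^{\otimes m}\to\Lambda$.
It is {\em normalized} if it vanishes whenever an argument is $1$.
We evaluate cochains on elements with coefficients in $Q$, or with matrix coefficients, by multiplying the coefficients in order.
For an odd element $a$ we write $c(a)=\sum_mc_m(a,\dots,a)$.
We put
$$
v=x_1\theta_1+\cdots+x_n\theta_n\in Q\otimes\Lambda.
$$
The space $Q\otimes\Lambda$ of formal polyvector fields is a graded Lie algebra under the Schouten bracket, with $Q\otimes\Lambda^q$ in degree $q-1$.
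We use the formality theorem \cite{Ko} in the form adapted to exterior algebras; see \cite{Se2} and \cite[\S3]{Ef}.

\begin{thm}[Kontsevich]\label{kont}
There is a $\mathrm{GL}(V)$-equivariant $L_\infty$-morphism $(U_j)_{j\ge1}$ from $Q\otimes\Lambda$ to the dg Lie algebra of normalized Hochschild cochains of $\Lambda$, such that $U_1(\beta)(v)=\beta$ for all $\beta$.
\end{thm}

The map $U_j$ has cohomological degree $1-j$ and commutes with the scalars in $\mathrm{GL}(V)$.
So for $\beta_i\in\sym^{p_i}V^*\otimes\Lambda^{q_i}$, the cochain $c=U_j(\beta_1,\dots,\beta_j)$ has the following properties.
\begin{equation}\label{arity}
c\text{ has }\textstyle\sum_ip_i-2(j-1)\text{ arguments},\qquad c(v)\in Q\otimes\Lambda^{\sum_iq_i-2(j-1)}.
\end{equation}

\begin{dfn}
A {\em potential} is an element $\pi\in\m^3\otimes\Lambda^{\ev}$ with $[\pi,\pi]=0$.
Its component in $Q\otimes\Lambda^0$ is its {\em function part} $\pi^0$.
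Adding $\sum_jU_j(\pi,\dots,\pi)/j!$ to the product of $\Lambda$ gives a strictly unital $A_\infty$-structure $b^\pi$ on $\Lambda$.
By \eqref{arity}, one has $b_1^\pi=0$, and $b_2^\pi$ is the product.
We denote by $\tw(\pi)$ the homotopy category of twisted complexes over $(\Lambda,b^\pi)$.
It is a triangulated category generated by one object, again written $k$, whose graded endomorphism algebra is $\Lambda$.
\end{dfn}

Each $g\in\m^3$ is a potential.
The next lemma is essentially in \cite{Ef,Se2}; our proof uses the functor of \cite{CHL}.

\begin{lem}\label{tw}
Let $S=Q/(g)$ be an isolated hypersurface singularity with $g\in\m^3$.
There is a fully faithful triangle functor $\tw(g)\to\ds(S)$ taking $k$ to $k$.
\end{lem}

\begin{proof}
Put $b=b^g$.
By \eqref{arity} we have $b(v)=g$.
Define an operator $d$ on $K=Q\otimes\Lambda$ by $d(a)=\sum_mb_m(a,v,\dots,v)$.
The $A_\infty$-relations and strict unitality give $d^2=\pm g$; the sign is immaterial.
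The contribution of $b_2$ to $d$ is the Koszul differential, and that of $U_j$ lowers the exterior degree by $2j-1$.
Thus $K$ is the Koszul resolution of $k$ equipped with a system of higher homotopies for $g$.
By \cite[\S7]{E}, this matrix factorization represents $k$ or $k[1]$.

The maps $\sum b(a_1,\dots,a_r,-,v,\dots,v)$ form an $A_\infty$-morphism $(\Lambda,b)\to\End_Q(K)$.
Modulo $\m$, the operator $d$ vanishes and the first component is left multiplication up to sign.
Hence the induced map $\Lambda\to\lend^*(K)$ is injective.
It is bijective, because both sides have dimension $2^n$.
Passing to twisted complexes, and shifting if necessary, we obtain the functor.
\end{proof}

\begin{dfn}\label{wt}
A {\em weight} is a vector $w\in(0,\hf)^n$.
It defines gradings by
$$
\deg x_i=w_i,\qquad\deg\theta_i=\hf-w_i.
$$
Note that all these numbers are positive.
To a map $\Lambda^{\otimes m}\to\Lambda$ which raises degrees by $e$ we assign the degree $e+\frac m2$.
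An element or a cochain has {\em order} $\ge e$ if its homogeneous components of degree less than $e$ vanish.
We write $Q_e$ for the space of polynomials of degree $e$, and $Q_{\ge e}$, $Q_{>e}$ for the obvious ideals.
\end{dfn}

If a cochain $c$ and elements $a_1,\dots,a_m$ are homogeneous, then
\begin{equation}\label{deg}
\deg c_m(a_1,\dots,a_m)=\deg c+\textstyle\sum_i(\deg a_i-\hf).
\end{equation}
The product of $\Lambda$ has degree $1$, the element $v$ has degree $\hf$, and the Schouten bracket lowers the total degree by $\hf$.
By \eqref{arity} and equivariance under diagonal matrices, $U_j$ lowers the total degree by $j-1$.
Hence, if a potential $\pi$ has order $\ge1$, then so has $b^\pi$.
In that case the degree $1$ part of $b^\pi$ is $b^{\bar\pi}$, where $\bar\pi$ denotes the degree $1$ part of $\pi$.

\begin{lem}\label{gauge}
Let $\pi$ be a potential of order $\ge1$.
Let $a\in\m\otimes\Lambda^{\od}$ be homogeneous of degree $\hf$, and suppose that its component in $V^*\otimes V$ is invertible.
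Then there exist a potential $\pi'$ and a strictly unital $A_\infty$-isomorphism $\Xi:(\Lambda,b^\pi)\to(\Lambda,b^{\pi'})$ with the following properties.
\begin{enumerate}[\rm(1)]
\item
$\pi'$ has order $\ge1$, and its function part is the image of $\pi^0$ under an automorphism of $Q$.
\item
$\Xi$ has order $\ge\hf$, and its degree $\hf$ part $\bar\Xi$ satisfies $\bar\Xi(a)=v$.
\end{enumerate}
\end{lem}

\begin{proof}
Applying a degree-preserving element of $\mathrm{GL}(V)$, we may assume that the component of $a$ in $V^*\otimes V$ is $v$.

Let $\beta\in\sym^pV^*\otimes\Lambda^{\od}$ be homogeneous of degree $\hf$, where either $p\ge2$, or $p=1$ and $\beta\in V^*\otimes\Lambda^{\ge3}$.
Then $\pi_t=\exp(t\operatorname{ad}\beta)\pi$ converges and is a potential of order $\ge1$.
Its function part arises from $\pi^0$ by the flow of the vector field component of $\beta$.
Put
$$
B_t=\textstyle\sum_{j\ge0}U_{j+1}(\beta,\pi_t,\dots,\pi_t)/j!.
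$$
This is a normalized cochain of order $\ge\hf$.
It equals $U_1(\beta)$ up to terms with more than $p$ arguments.
The $L_\infty$-relations give $\frac d{dt}b^{\pi_t}=[B_t,b^{\pi_t}]$.

Regard $B_t$ as a coderivation of the bar construction.
It does not increase the length of tensors, and its length-preserving part is locally nilpotent and independent of $t$.
So the equation $\frac d{dt}\Xi^t=B_t\Xi^t$ with $\Xi^0=1$ has a solution which is polynomial in $t$ on tensors of bounded length.
At $t=1$ we get a strictly unital $A_\infty$-isomorphism $\Xi^\beta:(\Lambda,b^\pi)\to(\Lambda,b^{\pi_1})$ of order $\ge\hf$.
If $p=1$, its first component is the exponential of the derivation $U_1(\beta)$.
If $p\ge2$, it equals $1+U_1(\beta)$ up to terms with more than $p$ arguments.

Write $a\equiv\sum_ix_i\theta_i'$ modulo $\m^2$.
The automorphism $\theta_i'\mapsto\theta_i$ of $\Lambda$ is unipotent and preserves degrees.
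Its logarithm is therefore $U_1(\beta)$ for some $\beta$ as above with $p=1$.
Replacing $a$ by $\bar\Xi^\beta(a)$, we achieve $a\equiv v$ modulo $\m^2$.
Next, if $a\equiv v-\beta$ modulo $\m^{p+1}$ with $\beta\in\sym^pV^*\otimes\Lambda^{\od}$ and $p\ge2$, then $\bar\Xi^\beta(a)\equiv v$ modulo $\m^{p+1}$.
Only finitely many monomials have degree $\hf$, so finitely many steps lead to $a=v$.
\end{proof}

\section{Invariance of weighted tangent cones}\label{s6}

Throughout this section, up to the applications at its end, $R=Q/(f)$ and $S=Q/(g)$ are isolated hypersurface singularities with $f,g\in\m^3$.
We assume that there is a triangle equivalence $\ds(R)\to\ds(S)$ taking $k$ to $k$.
Our goal is the following.

\begin{thm}\label{main}
Let $w$ be a weight for which $f$ has order $\ge1$.
Then $\varphi(g)-\lambda f\in Q_{>1}$ for some automorphism $\varphi$ of $Q$ and some scalar $\lambda\ne0$.
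\end{thm}

The proof needs five lemmas and a proposition.
Its starting point is that a triangulated category remembers the graded pieces of filtered objects.
Rickard and Rouquier \cite{RR} use this idea to recover the associated graded algebra of a selfinjective algebra.

\begin{dfn}
A {\em presentation} is a pair $(\pi,\Psi)$ as follows.
The potential $\pi$ has function part $\varphi(g)$ for some automorphism $\varphi$ of $Q$.
The functor $\Psi$ is a triangle equivalence from the triangulated subcategory of $\ds(R)$ generated by $k$ to $\tw(\pi)$, with $\Psi k=k$.
\end{dfn}

By Lemma \ref{tw}, there is a presentation with $\pi=g$.
Given a presentation, we use $\Psi$ to regard $R$-modules of finite length as objects of $\tw(\pi)$.
A finite-dimensional vector space is regarded as a direct sum of copies of $k$.

\begin{dfn}
Fix a presentation and a weight, and put $b=b^\pi$.
\begin{enumerate}[(1)]
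\item
A {\em complex} is a pair $Y=(L,\alpha)$.
Here $L$ is a finite-dimensional $\mathbb{R}$-graded vector space, and $\alpha\in\End_k(L)\otimes\Lambda^{\od}$ maps each $L_s$ into $L_{>s}\otimes\Lambda$ and satisfies $b(\alpha)=0$.
It is an object of $\tw(\pi)$.
We call it {\em admissible} if $\alpha$ has order $\ge\hf$.
The degree $\hf$ part $\bar\alpha$ is then its {\em symbol}.
\item
A {\em filtered morphism} $(L,\alpha)\to(L',\alpha')$ is an element $\phi\in\Hom_k(L,L')\otimes\Lambda^{\ev}$ which maps each $L_s$ into $L'_{\ge s}\otimes\Lambda$ and satisfies
\begin{equation}\label{closed}
\textstyle\sum b(\alpha',\dots,\alpha',\phi,\alpha,\dots,\alpha)=0.
\end{equation}
Its {\em symbol} is its degree $0$ part.
Since each $\theta_i$ has positive degree, the symbol is a graded linear map $L\to L'$.
\item
For each $s$, the subcomplexes $Y_{>s}\subseteq Y_{\ge s}$ of $Y$ give an exact triangle
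\begin{equation}\label{tri}
Y_{>s}\to Y_{\ge s}\xrightarrow{p}L_s\xrightarrow{\delta}Y_{>s}[1],
\end{equation}
where $\delta$ is represented, up to sign, by the restriction of $\alpha$ to $L_s$.
\item
A {\em graded module} is an $R$-module $L$ of finite length with an $\mathbb{R}$-grading such that $x_iL_s\subseteq L_{s+w_i}$.
A {\em model} of $L$ is a complex $Y$ on the graded space $L$, together with isomorphisms $L_{\ge s}\cong Y_{\ge s}$, one for each term of the filtration.
We require that, for each $s$, they extend to an isomorphism from the triangle $L_{>s}\to L_{\ge s}\to L_s\rightsquigarrow$ to \eqref{tri}, by an automorphism $\rho_s$ of $L_s$ with symbol $1$.
\end{enumerate}
\end{dfn}

Every graded module has a model.
Indeed, once $Y_{>s}$ is constructed, one defines $\alpha$ on $L_s$ by a cocycle representing the connecting morphism $L_s\to L_{>s}[1]\cong Y_{>s}[1]$.
Direct sums, degree shifts and the subcomplexes $Y_{\ge s}$ of models are again models.

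We shall also use the following direct consequence of \eqref{closed}.
Let $\phi:Y_{>s}\to Y'_{>s}$ be a filtered morphism, and let $\eta:L_s\to L'_s$ satisfy $\phi[1]\delta=\delta'\eta$ in $\tw(\pi)$.
Then a choice of homotopy extends $\phi$ to a filtered morphism $Y_{\ge s}\to Y'_{\ge s}$ with diagonal block $\eta$.

\begin{lem}\label{lift}
Let $h:L\to L'$ be a degree-preserving homomorphism of graded modules with models $Y$ and $Y'$.
Then $h$ is represented in $\tw(\pi)$ by a filtered morphism $Y\to Y'$ with symbol $h$.
\end{lem}

\begin{proof}
We use descending induction on $s$.
Suppose that $h_{>s}$ has been represented as required.
Extend the representative to a filtered morphism $\phi:Y_{\ge s}\to Y'_{\ge s}$ with diagonal block $\rho'_sh_s\rho_s^{-1}$.
Then $\phi$ has the right symbol.
The difference $h_{\ge s}-\phi$ in $\tw(\pi)$ vanishes on $Y_{>s}$ and is killed by $p'$.
So it equals $\psi p$ for some $\psi:L_s\to Y'_{\ge s}$ with $p'\psi p=0$.

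The symbols of the endomorphisms $e$ of $L_s$ with $ep=0$ form a left ideal of $\End_k(L_s)$.
Choose such an $e$ whose symbol is an idempotent generating this ideal.
The composite of $p'\psi$ with any linear map $L'_s\to L_s$ kills $p$, and hence $p'\psi(1-e)$ has symbol zero.
Now $\phi+\psi(1-e)p$ is a filtered morphism which represents $h_{\ge s}$ and has the same symbol as $\phi$.
\end{proof}

\begin{lem}\label{inv}
Assume that $\pi$ has order $\ge1$.
Let $\phi:Y=(L,\alpha)\to Y'=(L',\alpha')$ be a filtered morphism with symbol $h$.
\begin{enumerate}[\rm(1)]
\item
If $h$ is surjective and $Y$ is admissible, then $Y'$ is admissible.
\item
If $h$ is injective and $Y'$ is admissible, then $Y$ is admissible.
\item
If $Y$ and $Y'$ are admissible, then $\bar\alpha'h=h\bar\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Let a superscript $(r)$ denote the part of a matrix which raises the grading of the underlying vector spaces by $r$.

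(1) The diagonal part $\phi^{(0)}$ has a right inverse of order $\ge0$.
The $(r)$-part of \eqref{closed} expresses $\alpha'^{(r)}\phi^{(0)}$ as a sum of terms whose arguments are $\phi$, $\alpha$, and the $\alpha'^{(r')}$ with $r'<r$.
By induction on $r$ and \eqref{deg}, these terms have order $\ge\hf$.
Hence so has $\alpha'^{(r)}$.

(2) The argument is the same, with a left inverse of $\phi^{(0)}$.

(3) The degree $\hf$ part of \eqref{closed} reads $\sum b^{\bar\pi}(\bar\alpha',\dots,\bar\alpha',h\otimes1,\bar\alpha,\dots,\bar\alpha)=0$.
By strict unitality this is the asserted equality.
\end{proof}

\begin{dfn}
A weight is {\em good} if there is a presentation $(\pi,\Psi)$ such that $\pi$ has order $\ge1$ and every model of every graded module is admissible, with symbol given by multiplication by $v$.
Such a presentation is said to be {\em adapted} to the weight.
\end{dfn}

Goodness can be tested on a single module.

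\begin{lem}\label{test}
Fix a weight, and let $(\pi,\Psi)$ be a presentation with $\pi$ of order $\ge1$.
Suppose that some graded module $P=Q/I$ with $I\subseteq Q_{>1/2}$ has an admissible model.
Then the weight is good.
\end{lem}

\begin{proof}
Let $Y=(L,\alpha)$ be a model of a graded module, and fix $s$.
The module $L'=L_{\ge s}/L_{>s+1/2}$ is a quotient of a direct sum of degree shifts of $P$.
By Lemmas \ref{lift} and \ref{inv}(1), any model $Y'$ of $L'$ is admissible.
Lemma \ref{lift}, applied to $L_{\ge s}\to L'$, gives a filtered morphism $Y_{\ge s}/Y_{>s+1/2}\to Y'$ with symbol $1$.
By Lemma \ref{inv}(2) its source is admissible.
The entries of $\alpha$ from $L_s$ to $L_{>s+1/2}$ have degree greater than $\hf$ in any case.
As $s$ is arbitrary, $Y$ is admissible.

Let $a$ be the value at $1$ of the symbol of the given model of $P$.
Since $I\subseteq Q_{>1/2}$, we can view $a$ as an element of $\m\otimes\Lambda^{\od}$ of degree $\hf$.
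For $\ell\in L_s$, apply Lemmas \ref{lift} and \ref{inv}(3) to $L_{\ge s}\to L'$ and to the map from a shift of $P$ to $L'$ sending $1$ to $\ell$.
We get $\bar\alpha(\ell)=a\ell$.
Thus the symbol of every model is multiplication by $a$.

The equivalence $\Psi$ induces a bijection of $\lhom(k,k[1])=\Lambda^{\od}$.
It preserves $\Lambda^{\od}\cap\Lambda^{\ge3}$, which is the product of $\Lambda^{\od}$ with the radical of $\lend(k)$.
So it induces an automorphism $\Psi_1$ of the quotient $V$.
A homogeneous vector $\nu\in V=\Ext_R^1(k,k)$ defines a graded module of length two, which has a model whose only entry is $\pm\Psi(\nu)$.
Admissibility shows that $\Psi_1$ does not lower degrees.
The degree-preserving part of $\Psi_1$ is therefore invertible, and up to sign it is the component of $a$ in $V^*\otimes V$.

Now take $\pi'$ and $\Xi$ as in Lemma \ref{gauge}.
They give a triangle equivalence $\tw(\pi)\to\tw(\pi')$ with $(L,\alpha)\mapsto(L,\Xi(\alpha))$, and hence a new presentation.
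Models go to models, since $\Xi$ is strictly unital.
The new model of $P$ is admissible with symbol $\bar\Xi(a)=v$.
By the first two paragraphs, the new presentation is adapted to the weight.
\end{proof}

At a good weight, one can read off the initial form of $f$.

\begin{prop}\label{read}
Let $(\pi,\Psi)$ be adapted to a weight for which $f$ has order $\ge1$.
Let $\bar f$ be the degree $1$ part of $f$, which may be zero.
Then $\bar\pi=\lambda\bar f$ for some scalar $\lambda\ne0$.
\end{prop}

\begin{proof}
Put $\Phi=b^{\bar\pi}(v)$, a homogeneous element of $Q\otimes\Lambda$ of degree $1$.
Let $Y=(L,\alpha)$ be a model of the graded module $L=Q/Q_{\ge1}$.
The degree $1$ part of the equation $b^\pi(\alpha)=0$ says that $\Phi$ vanishes in $L\otimes\Lambda$.
For $I\ne\emptyset$, the coefficient of $\theta_I$ in $\Phi$ has degree less than $1$, so it is zero.
Thus $\Phi\in Q_1$.

Suppose that $\bar\pi\notin Q$.
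Let $m$ be the least polynomial degree occurring in the component of $\bar\pi$ in $Q\otimes\Lambda^{\ge2}$.
By \eqref{arity}, for $j\ge2$ the terms of $U_j(\bar\pi,\dots,\bar\pi)(v)$ involving only the function part vanish, and the other terms lie in $\m^{m+1}\otimes\Lambda$.
So $\Phi\equiv\bar\pi$ modulo $\m^{m+1}$, which contradicts $\Phi\in Q$.
Hence $\bar\pi\in Q$, and \eqref{arity} gives $\bar\pi=\Phi$.

It remains to show that a nonzero functional $\ell:Q_1\to k$ kills $\Phi$ if and only if it kills $\bar f$.
Consider the graded $Q$-module $N=Q/(Q_{>1}+\ker\ell)$, with $N_1$ identified with $k$ by $\ell$.
Its submodule $M=N_{>0}$ is killed by $f$.
We have exact sequences of graded $R$-modules
$$
0\to L_{>0}\to L\to k\to0,\qquad0\to k\to M\to L_{>0}\to0.
$$
Let $\kappa\in\Ext_R^2(k,k)$ be their Yoneda product.
Write $f=\sum_ix_if_i$.
The syzygies of $x_1,\dots,x_n$ over $R$ are generated by the Koszul relations and by $(f_1,\dots,f_n)$.
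The cocycle representing $\kappa$ vanishes on the former and takes the value $\pm\ell(\bar f)$ on the latter.
Hence $\kappa$ is $\pm\ell(\bar f)$ times the Eisenbud operator.
In particular, $\kappa$ is invertible in $\ds(R)$ if and only if $\ell(\bar f)\ne0$.

We now compute $\kappa$ in $\tw(\pi)$.
Let $Z$ be a model of $M$, and put $X=Z/Z_{\ge1}$.
By Lemma \ref{lift}, the map $M\to L_{>0}$ induces a filtered morphism $\phi:X\to Y_{>0}$ with symbol $1$.
Its diagonal blocks are invertible, so it is an isomorphism in $\tw(\pi)$.
Let $\delta_1:X\to k[1]$ be the connecting morphism of $Z$.
Let $\delta_0:k\to X[1]$ correspond under $\phi$ to the connecting morphism of $Y$.
Then $\delta_1[1]\delta_0$ agrees with $\kappa$ up to an automorphism of $k[2]$.

A cocycle representing $\delta_0$ extends $X$ to a complex $Y'$ on the space $L$.
The morphism $\phi$ extends to a filtered morphism $Y'\to Y$ with symbol $1$.
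By Lemma \ref{inv}, the complex $Y'$ is admissible with symbol $v$.
The matrices of $Y'$ and $Z$ agree on $X$.
Together with a zero entry from $N_0$ to $N_1$, they form an element $\alpha'\in\End_k(N)\otimes\Lambda^{\od}$ of order $\ge\hf$, whose degree $\hf$ part is multiplication by $v$.

By the definition of composition in $\tw(\pi)$, the entry of $b^\pi(\alpha')$ from $N_0$ to $N_1$ is $\pm\delta_1[1]\delta_0\in\Lambda^{\ev}$.
The scalar term of this entry is its part of total degree $1$, which is $\ell(\Phi)$.
So $\kappa$ is invertible if and only if $\ell(\Phi)\ne0$, and the proof is complete.
\end{proof}

The last two lemmas allow us to vary the weight.

\begin{lem}\label{min}
Fix a weight for which $f$ has order $\ge1$, and put $P=Q/Q_{>1/2}$.
Let $q:L\to W$ be a surjection of $P$-modules with $\m W=0$.
If an endomorphism $\psi$ of $W$ in $\ds(R)$ satisfies $\psi q=0$, then $\psi$ lies in the radical of $\lend(W)$.
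\end{lem}

\begin{proof}
Write $f=\sum_ix_if_i$ with $f_i\in Q_{>1/2}$.
The matrix factorization of $k$ is the Koszul complex of the $x_i$, with the homotopy given by the $f_i$ added to its differential.
As the $f_i$ kill $P$, the space $\lhom^*(k,L)$ is the Koszul cohomology $H^*(x_1,\dots,x_n;L)$, functorially in the $P$-module $L$.
The top cohomology is $L/\m L$, and for $L=k$ it is $\Lambda^n$.
Hence every morphism $k\to W[n]$ belonging to $W\otimes\Lambda^n$ factors through $q[n]$.
So $\psi$ kills $W\otimes\Lambda^n$, which means that its component in $\End_k(W)\otimes\Lambda^0$ is zero.
\end{proof}

\begin{lem}\label{both}
Fix a presentation.
Let $w$ be a weight for which $f$ has order $\ge1$, and let $P=Q/Q_{>1/2}$ be formed with respect to $w$.
Let $w'$ be a weight such that each strict inequality between the $w$-degrees of monomials of $P$ also holds between their $w'$-degrees.
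Then some twisted complex on $P$ is a model of $P$ both for $w$ and for $w'$.
\end{lem}

\begin{proof}
Let $Y=(P,\alpha)$ be a model for $w'$.
Fix $s$, and let $W=P_s$ be the component of $w$-degree $s$.
Decompose it as $W_1\oplus\cdots\oplus W_r$ in decreasing order of $w'$-degree.
Put $W^j=W_1\oplus\cdots\oplus W_j$ and $L^j=P_{>s}\oplus W^j$.
The $L^j$ are consecutive terms of the $w'$-filtration, so the model identifies them with subcomplexes $Y^j$ of $Y$.
Let $q^j:L^j\to W^j$ be the projection of $R$-modules.

We prove two statements by induction on $j$.
First, $\alpha$ has no entries from $W^j$ to itself, so that the projection $p^j:Y^j\to W^j$ is a morphism of twisted complexes.
Second, $p^j=\sigma^jq^j$ for a block triangular automorphism $\sigma^j$ of $W^j$ whose diagonal blocks have symbol $1$.

Both are trivial for $j=0$; assume them for $j$.
The connecting morphism $W_{j+1}\to L^j[1]$ is killed by $q^j[1]$, because the extension $W^{j+1}$ of $W_{j+1}$ by $W^j$ splits.
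So the connecting morphism $W_{j+1}\to Y^j[1]$ is killed by $p^j[1]$.
The latter composite is, up to sign, the block of $\alpha$ from $W_{j+1}$ to $W^j$.
This gives the first statement.
Let $\rho$ be the automorphism of $W_{j+1}$ provided by the model.
The morphisms $p^{j+1}$ and $(\sigma^j\oplus\rho)q^{j+1}$ agree on $L^j$ and have the same component in $W_{j+1}$.
Their difference is thus a composite $L^{j+1}\to W_{j+1}\to W^j$, which gives the second statement.

Complete the isomorphisms $L^0\cong Y^0$ and $L^r\cong Y^r$ to an isomorphism of triangles by an automorphism $\rho_s$ of $W$.
Then $\rho_sq^r=p^r=\sigma^rq^r$.
By Lemma \ref{min}, the automorphisms $\rho_s$ and $\sigma^r$ have the same scalar part $u_s\in\mathrm{GL}(W)$.
Hence $u=\bigoplus_su_s$ preserves the $w'$-filtration of $P$ and induces the identity on its graded pieces.
Transport the isomorphisms of the model along $u^{-1}:Y\to(P,u^{-1}\alpha u)$.
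The result is still a model for $w'$.
It is also a model for $w$, since $u_s^{-1}\rho_s$ has symbol $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $w^0=(\frac25,\dots,\frac25)$ and $w^t=(1-t)w^0+tw$ for $0\le t\le1$.
As $f\in\m^3$, the series $f$ has $w^t$-order $\ge\frac65(1-t)+t$.
This number is at least $1$, and it exceeds $1$ for $t<1$.
Let $T$ be the set of those $t$ for which $w^t$ is good.

For $w^0$, the potential $g$ has order $\ge\frac65$, and $Q_{>1/2}=\m^2$.
Every entry of a model of $Q/\m^2$ has order $\ge\frac25+\frac1{10}=\hf$.
So $0\in T$ by Lemma \ref{test}.

Fix $t$, and form $P=Q/Q_{>1/2}$ with respect to $w^t$.
We use the monomial bases of $Q\otimes\Lambda$ and $\End_k(P)\otimes\Lambda$.
The degree of each basis element depends continuously on the weight.
For $t'$ close to $t$, the weights $w^t$ and $w^{t'}$ satisfy the hypothesis of Lemma \ref{both}.

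Suppose that $t$ lies in the closure of $T$.
Only finitely many basis elements of $Q\otimes\Lambda$ have $w^t$-degree less than $1$, and only finitely many of $\End_k(P)\otimes\Lambda$ have $w^t$-degree less than $\hf$.
Choose $t'\in T$ so close to $t$ that these inequalities persist for $w^{t'}$.
Take a presentation adapted to $w^{t'}$.
Its potential has $w^t$-order $\ge1$.
The common model of $P$ given by Lemma \ref{both} is admissible for $w^{t'}$, and hence for $w^t$.
Lemma \ref{test} shows $t\in T$.
Thus $T$ is closed.

Suppose that $t\in T$ and $t<1$, and take a presentation $(\pi,\Psi)$ adapted to $w^t$.
Here $\bar f=0$, so Proposition \ref{read} shows that all terms of $\pi$ have $w^t$-degree greater than $1$.
Let $t'$ be close enough to $t$.
Since all $x_i$ and $\theta_i$ have positive degree, $\pi$ has $w^{t'}$-order $\ge1$.
Likewise, all monomials in the ideal defining $P$ have $w^{t'}$-degree greater than $\hf$.
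The matrix of a common model of $P$ is $v$ plus terms of $w^t$-degree greater than $\hf$.
These terms have $w^{t'}$-degree greater than $\hf$, while $v$ has degree $\hf$ for every weight.
So the model is admissible for $w^{t'}$, and Lemma \ref{test} shows $t'\in T$.

Consequently $T=[0,1]$, and $w$ is good.
For a presentation adapted to $w$, Proposition \ref{read} gives $\pi^0-\lambda f\in Q_{>1}$ with $\lambda\ne0$.
Since $\pi^0=\varphi(g)$ for some automorphism $\varphi$, the theorem is proved.
\end{proof}

We now drop the standing assumptions of this section and deduce the remaining results of Section \ref{s1}.

\begin{proof}[Proof of Theorem \ref{thmb}]
Assertions (1) and (2) were proved in Section \ref{s3}.
Assertion (3) follows from Corollary \ref{red} and Theorem \ref{main}.
Suppose $\dim R=\dim S$.
By (1), the quadratic parts of the two equations have the same rank.
If this rank is positive, they define isomorphic tangent cones.
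Otherwise $R$ has multiplicity $e\ge3$, and we apply (3) with all weights equal to $1/e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thma}{\rm(a)}]
Let $R$ and $S$ be singularly equivalent.
By Corollary \ref{red} it suffices to show $Q/(f)\cong Q/(g)$ for their residual parts $f$ and $g$, and we may assume $n>0$.
Write $J(f)$ for the Jacobian ideal.
By Saito's theorem \cite{Sa}, an isolated hypersurface singularity is weighted homogeneous if and only if its equation lies in its Jacobian ideal.
The equation is then a weighted homogeneous polynomial in suitable coordinates.
This condition passes to residual parts.
So $g\in J(g)$, and we may assume that $f$ is homogeneous of degree $1$ for positive weights $w_i$.

As $f\in\m^3$ has an isolated critical point, for each $i$ it contains a monomial $x_i^ax_j$ with $a\ge2$.
Hence $w_i<\hf$.
By Theorem \ref{main}, after changing coordinates in $g$ and rescaling it, we have $g-f\in Q_{>1}$.

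Suppose $g\ne f$, and let $h$ be the initial form of $g-f$, of degree $s>1$.
The element $\sum_iw_ix_i\partial_ig-g$ of $J(g)$ has initial form $(s-1)h$.
The initial forms $\partial_if$ of the $\partial_ig$ are a regular sequence, so they generate the initial ideal of $J(g)$.
Thus $h=\sum_ia_i\partial_if$ with $a_i$ homogeneous of degree $w_i+s-1$.
The substitution $x_i\mapsto x_i-a_i$ in $g$ increases $s$.
Repeating this, we obtain a convergent sequence of automorphisms whose limit takes $g$ to $f$.
\end{proof}

Recall that a series is {\em semi-weighted homogeneous} if its initial form for some positive weights has an isolated critical point.
This form is called its {\em principal part}.

\begin{cor}\label{semi}
Let $R$ and $S$ be singularly equivalent isolated hypersurface singularities.
If the residual part of $R$ is semi-weighted homogeneous, then so is that of $S$, with the same principal part in suitable coordinates.
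Hence $R$ and $S$ have the same Milnor number.
If moreover $\dim R=\dim S$, they have the same embedded topological type.
\end{cor}

\begin{proof}
Normalize the principal part to have degree $1$.
As in the previous proof, its weights are less than $\hf$, so Theorem \ref{thmb}(3) applies.
The scalar $\lambda$ is absorbed by a weighted rescaling of the variables.
The principal part determines the Milnor number \cite{AGV} and the topological type \cite{DG}.
\end{proof}

\end{document}
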